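\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,pifont,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sA}{\mathsf{A}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\title{Singular vortex patches in three-dimensional slightly viscous flows}
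\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 3d Navier--Stokes equations with small viscosity for bounded initial vorticities whose velocity need not be Lipschitz. No symmetry or smallness is assumed. For vortex patches with edges and vertices, we prove that the solution is smooth on a time interval independent of the viscosity, that its vorticity is uniformly bounded, and that this vorticity converges strongly in the inviscid limit. The only compatibility condition is the tangency of the vorticity along the edges, and it is automatic for a single patch in an irrotational fluid. The same conclusions hold for any bounded vorticity which satisfies a H\"older coherence condition of Constantin--Fefferman type at the initial time, and the uniform bounds survive perturbations whose size is any positive power of the viscosity. Examples show that the tangency cannot be dropped, and that the H\"older modulus, the order of the time interval and the size of the perturbations are optimal for the vorticity bound.
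\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Regions of vorticity with a sharp boundary are a basic model for the coherent structures observed at high Reynolds number. In a homogeneous incompressible fluid filling $\DD=\RR^3$ or $\DD=\TT^3=(\RR/2\pi\mathbb{Z})^3$, they evolve according to the Navier--Stokes equations
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_t v+v\cdot\nabla v-\nu\Delta v+\nabla p=0,\qquad (t,x)\in(0,\infty)\times\DD,\\[1mm]
\Div v=0,\\[1mm]
v|_{t=0}=v_0.
\end{array}\right.\tag{NS$_\nu$}
\end{equation}
Here $v$ is the velocity, $p$ the pressure and $\nu>0$ the viscosity. For $\nu=0$ one gets the Euler equations (E). The vorticity $\omega=\curl v$ obeys
\begin{equation}\label{vort}
\partial_t\omega+v\cdot\nabla\omega-\nu\Delta\omega=\omega\cdot\nabla v.
\end{equation}
For fixed $\nu$, a datum in $H^1$ generates a smooth solution for a short time, but the time given by the parabolic theory tends to zero with $\nu$. A lifespan independent of $\nu$ requires a control of the stretching term $\omega\cdot\nabla v$ which does not rely on dissipation. Let us review the situations in which such a control is known.

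\smallskip
\ding{202} {\it Lipschitz flows.} For smooth data, the uniform lifespan and the inviscid limit go back to Swann \cite{Sw} and Kato \cite{Ka}; see also Constantin \cite{Co}. They hold in $H^\sigma$ with $\sigma>5/2$, see Masmoudi \cite{Ma}, and in the critical Besov spaces embedded in the Lipschitz class, see Guo, Li and Yin \cite{GLY}. Discontinuous vorticities can be reached through the striated regularity of Chemin \cite{Ch}. In dimension three, patches with a $C^{1+s}$ boundary were treated by Gamblin and Saint Raymond \cite{GS} for (E) and by Danchin \cite{Da} for \eqref{NS}, uniformly in $\nu$. Sueur \cite{Su} described the viscous layer along the boundary. All these results are built on a Lipschitz bound for the velocity.

\smallskip
\ding{203} {\it Planar singular patches.} In the plane there is no stretching, and bounded vorticity is enough for global well-posedness \cite{Yu}. The inviscid limit holds in this class for the velocity \cite{Ch2}, and also strongly for the vorticity \cite{CDE,CCS}. A corner of a patch generally makes $\nabla v$ diverge logarithmically, and we refer to \cite{EJ} for the resulting dynamics. Chemin \cite[Chapter 9]{Ch} proved that the velocity remains Lipschitz, and the boundary regular, away from the transported singular set. Hmidi \cite{Hm} obtained the analogous statement for the Navier--Stokes equations, uniformly in $\nu$. A stretching term reappears in the planar Boussinesq system. There, singular patches were handled by Hassainia and Hmidi \cite{HH} when the density is constant near the singular set, and by Hmidi, Houamed and Zerguine \cite{HHZ} when its gradient vanishes there to a sufficient order.

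\smallskip
\ding{204} {\it Bounded vorticity in dimension three.} The Euler equations are ill-posed at this level of regularity \cite{BL,EM}. Positive results below the Lipschitz class rely on a symmetry which reduces \eqref{vort} to a scalar equation. For axisymmetric flows without swirl, see Danchin \cite{Da2} and, for the sharpness of his assumption, Bang and Cheskidov \cite{BaC}. In another direction, Constantin and Fefferman \cite{CF} discovered that the stretching is depleted when neighboring vorticity vectors are almost parallel; see also \cite{CFM,BB}. Their criteria are conditional, since the coherence is assumed on the whole time interval.

\smallskip
\ding{70} {\bf Aims and main results.} To our knowledge, it has remained open whether a three-dimensional patch with an edge has a lifespan independent of the viscosity in the absence of symmetry. We answer this question positively and obtain a local in time counterpart of \cite{Hm} in dimension three. We denote by $\YY$ the space of divergence-free fields such that
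$$
\|v\|_{\YY}\triangleq\|v\|_{L^2}+\|\curl v\|_{L^2}+\|\curl v\|_{L^\infty}<\infty .
$$
For $v_0\in\YY$, we let $v_\nu$ be the maximal strong solution of \eqref{NS}, $\omega_\nu$ its vorticity and $\Psi_\nu$ its flow. By a {\it singular patch of class $C^{1+s}$} we mean a vorticity which, locally and up to a $C^{1+s}$ change of variables, is of class $C^s$ on each cell of a polyhedral partition. The union of the edges and vertices is its singular set $\Sigma_0$; see Definition \ref{def-patch}. Our first result follows from the general statement given in Theorem \ref{th-gen}.

\begin{theorem}\label{th1}
Let $s\in(0,1)$ and $v_0\in\YY$. Assume that $\omega_0=\curl v_0$ is a singular patch of class $C^{1+s}$ and that, at each point of $\Sigma_0$, the one-sided limits of $\omega_0$ are tangent to all the faces through this point. Then there exist $T,C_0>0$, independent of $\nu\in(0,1]$, such that the following holds.
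\begin{enumerate}
\item The solution $v_\nu$ exists on $[0,T]$, is smooth for $t>0$, and
$$
\sup_{t\in[0,T]}\|\omega_\nu(t)\|_{L^2\cap L^\infty}\leqslant C_0 .
$$
\item The Euler equations have a unique solution $v\in C([0,T];L^2)\cap L^\infty(0,T;\YY)$ with datum $v_0$, and for every $p\in[2,\infty)$,
$$
\|v_\nu(t)-v(t)\|_{L^2}\leqslant C_0(\nu t)^{\frac12\exp(-C_0t)},\qquad
\lim_{\nu\to0}\,\sup_{t\in[0,T]}\|\omega_\nu(t)-\curl v(t)\|_{L^p}=0 .
$$
\item For $x\notin\Sigma_0$ and $t\in(0,T]$,
$$
\big|\nabla v_\nu\big(t,\Psi_\nu(t,x)\big)\big|\leqslant C_0\log\Big(e+\frac1{d(x,\Sigma_0)}\Big)+C_0\,\nu^{\frac14}t^{-\frac12}.
$$
Outside $\Psi_\nu(t,\Sigma_0)$, the images of the faces by $\Psi_\nu(t)$ are locally of class $C^{1+s/80}$, uniformly in $t$ and $\nu$.
\end{enumerate}
\end{theorem}

The second result allows arbitrarily rough vorticities. It turns the coherence condition of \cite{CF} into an assumption on the initial datum alone.

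\begin{theorem}\label{th2}
Let $s\in(0,1]$, $A>0$ and $v_0\in\YY$. Assume that
\begin{equation}\label{coh}
|\omega_0(x)\times\omega_0(y)|\leqslant A|x-y|^s\qquad\text{for a.e. }x,y\in\RR^3 .
\end{equation}
Then assertions {\rm(1)} and {\rm(2)} of Theorem \ref{th1} hold with $T=c_\star s/\max\{1,\|v_0\|_{\YY},\sqrt A\}$, where $c_\star>0$ is an absolute constant.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For a single patch $\omega_0=f\,{\bf 1}_\Omega$ with $f\in C^s$, the tangency follows from $\Div\omega_0=0$. Theorem \ref{th1} then needs no compatibility condition. In general, vortex lines may cross the faces and be refracted there, so that \eqref{coh} fails.
\item Condition \eqref{coh} holds if $\omega_0=fX$ with $f\in L^\infty$ scalar and $X\in C^s$. This covers knotted vortex tubes with an arbitrary measurable cross-section.
\item In both theorems, assertion (1) is stable under arbitrary perturbations of size $\nu^\kappa$ in $\YY$, for any $\kappa>0$; see Corollary \ref{cor-pert}.
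\item By reflection, Theorem \ref{th1} applies in the cube $(0,\pi)^3$ with the slip conditions $v\cdot n=0$, $\omega\times n=0$, when $\omega_0$ is H\"older continuous and is parallel to the edges on the edges. An edge condition also occurs in \cite{EJ2}, for Lipschitz Euler flows in a polyhedral cone.
\item The exponent $s/80$ has not been optimized. We do not obtain the arbitrarily small loss of boundary regularity known in the plane \cite{Hm}.
\end{enumerate}
\end{remark}

To test the assumptions we use flows independent of $x_3$, a classical source of counterexamples; compare \cite{EM}. Let $\bar v$ be the steady flow of Bahouri and Chemin \cite{BC} on $\TT^2$, with zero mean and vorticity $\sgn(\sin x_1\sin x_2)$.

\begin{theorem}\label{th3}
Let $\DD=\TT^3$ and $v_0=(\bar v,g_0)$ with $g_0=g_0(x_1,x_2)$.
\begin{enumerate}
\item Let $g_0=\delta\sin x_2$ with $\delta>0$. For every $t>0$ there exist $\kappa,\nu_0>0$, independent of $\delta$, such that $\|\omega_\nu(t)\|_{L^\infty}\geqslant\delta\,\nu^{-\kappa}$ for $\nu\leqslant\nu_0$.
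\item Let $\mu$ be a concave modulus of continuity with $\mu(1)=1$. There exists $g_0$ such that $\|v_0\|_{\YY}\leqslant C$ and $|\omega_0(x)\times\omega_0(y)|\leqslant C\mu(|x-y|)$, with $C$ absolute, and for every $t>0$,
$$
\limsup_{r\to0}\frac{\mu(r)}{r^{1-\exp(-2t/\pi)}}=\infty\quad\Longrightarrow\quad\lim_{\nu\to0}\|\omega_\nu(t)\|_{L^\infty}=\infty .
$$
\end{enumerate}
\end{theorem}

The first example is a singular patch which violates only the tangency. By letting $\delta$ depend on $\nu$, it also shows that powers of $\nu$ cannot be replaced by a slower rate in Corollary \ref{cor-pert}. The second example shows that no modulus weaker than all H\"older moduli can be used in \eqref{coh}. For $\mu(r)=r^s$ with $s\leqslant\frac12$, the bound is lost by the time $3s$, so the dependence of $T$ on $s$ in Theorem \ref{th2} has the right order. These solutions are global. They show the optimality of the vorticity bound and say nothing about the true lifespan.

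Let us describe the proof of the uniform estimates.

\smallskip
\textcircled{\bf a} {\it Regular directions.} We attach a single vector $a(t)$ to a particle $x(t)$, let it be stretched by the flow, and differentiate the whole solution in this constant direction. The field $w=a(t)\cdot\nabla v$ solves the linearized equation, with no viscous commutator. The motion of $a(t)$ replaces $w$ by $w-w(x(t))$ in the lower order term. This cancellation propagates a H\"older estimate for $w$ at the one point $x(t)$, which keeps $a(t)$ bounded. The weights are those of Bony's two-microlocal spaces \cite{Bo}, and their exponent deteriorates in time as in the losing estimates of \cite{BC}.

\smallskip
\textcircled{\bf b} {\it Transverse vorticity.} As in \cite{Ch,GS}, two regular directions $b,c$ control the full gradient by $\log(1/|b\times c|)$. We split $\omega_0(x)$ into a regular direction and a remainder bounded by a power of $|b\times c|$. For a short time, a logarithmic stretching rate can be absorbed by such an order of vanishing, or by a power of the diffusivity. This technique was used in \cite{HHZ} for the planar Boussinesq system.

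\smallskip
\textcircled{\bf c} {\it Diffusion.} Both estimates remain valid along any path that differs from a trajectory by an error of size $\nu^{1/4}$. We insert them in the stochastic Cauchy formula of Constantin and Iyer \cite{CI}. The other paths have probability $O(\sqrt\nu)$, which outweighs their largest possible stretching.

\smallskip
\ding{70} {\bf Outline of the paper.} Section \ref{sec-tools} introduces regular directions and singular patches, and gives the smoothing estimates. Section \ref{sec-life} contains the general theorem and its proof. The inviscid limit is studied in Section \ref{sec-limit}, and Theorem \ref{th3} is proved in Section \ref{sec-opt}. Three standard lemmas are proved in the Appendix.

\section{Tools for singular patches}\label{sec-tools}

\subsection{Notation}
\begin{itemize}
\item Functions on $\TT^3$ are identified with periodic functions on $\RR^3$. The points $x,y$ always range over $\RR^3$, while Lebesgue norms of solutions are taken over $\DD$.
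\item $\nabla v$ is the Jacobian matrix, so that $a\cdot\nabla v=(\nabla v)a$. The divergence of a matrix is taken row by row. We set $(f\otimes g)_{ij}=f_ig_j$ and $f\odot g=f\otimes g+g\otimes f$.
\item $C^s$ is the space of bounded $s$-H\"older functions, and $\mathbb{P}$ is the Leray projector.
\item $C$ denotes absolute constants. Constants written $C_0$ may depend on the data, but never on $\nu$.
\end{itemize}

\subsection{Dyadic decomposition}
Fix a smooth radial function $\chi$ equal to $1$ for $|\xi|\leqslant\frac12$ and to $0$ for $|\xi|\geqslant1$. Set $S_q=\chi(2^{-q}D)$ for $q\geqslant0$, $S_q=0$ for $q<0$, and $\Delta_q=S_{q+1}-S_q$. For $q\geqslant0$, the spectrum of $\Delta_qf$ lies in $\{2^{q-1}\leqslant|\xi|\leqslant2^{q+1}\}$. We shall use Bernstein's inequalities and, for $q\geqslant0$ and $\Div v=0$, the classical facts \cite[Chapter 2]{BCD}
\begin{equation}\label{LP}
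\Delta_qv=\Delta_q(-\Delta)^{-1}\curl\omega,\qquad
\|e^{\tau\Delta}\Delta_qf\|_{L^\infty}\leqslant Ce^{-\tau4^q/C}\|\Delta_qf\|_{L^\infty}.
\end{equation}
The composition of $\Delta_q$, $q\geqslant0$, with a smooth homogeneous multiplier of degree $l$ has a kernel $2^{(3+l)q}k(2^q\cdot)$, where $k$ is a fixed Schwartz function. If $\rho\geqslant2^{-q}$ is $1$-Lipschitz, then $\rho(y')\leqslant\rho(y)(1+2^q|y-y'|)$. Hence, for $s\in(0,1]$,
\begin{equation}\label{conv}
\int_{\RR^3}2^{3q}\big|k(2^q(y-y'))\big|\,\big(1+2^q|y-y'|\big)\,\rho(y')^s\,dy'\leqslant C_k\,\rho(y)^s .
\end{equation}

\subsection{Regular directions}
The following quantity measures how far a function is, near one point, from being invariant in one direction.

\begin{definition}\label{def-dir}
Let $s\in(0,1]$, $\varepsilon\geqslant0$ and $d_x(y)\triangleq\min\{1,|y-x|+\varepsilon\}$. For a bounded scalar or vector function $f$ and $x,a\in\RR^3$, we set
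$$
[f]_{x,a}\triangleq\inf\big\{\Lambda:\ a\cdot\nabla f=\Div F\ \text{ in }\mathcal{D}'(\RR^3),\quad|F|\leqslant\Lambda\,d_x^{\,s}\ \text{ a.e.}\big\}\in[0,\infty].
$$
\end{definition}

This quantity is subadditive and homogeneous in $f$ and in $a$. It does not increase when $s$ decreases or when $\varepsilon$ increases. The parameter $\varepsilon$ is needed only in Corollary \ref{cor-pert}.

We call {\it polyhedral cone} the interior of a finite union of closed convex polyhedral cones with vertex $0$ and nonempty interior. Wedges, half-spaces and $\RR^3$ are allowed. The boundary of such a cone is a finite union of non-overlapping closed convex plane sectors $\Gamma$ with vertex $0$, called its {\it faces}. We denote by $n_\Gamma$ a unit normal to $\Gamma$.

\begin{lemma}\label{lem-dir}
The following assertions hold.
\begin{enumerate}
\item If $|f|\leqslant\Lambda d_x^{\,s}$, then $[f]_{x,a}\leqslant\Lambda|a|$.
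\item If $\Div\omega=0$ and $|a\times\omega|\leqslant\Lambda d_x^{\,s}$, then $[\omega]_{x,a}\leqslant\sqrt2\,\Lambda$.
\item If $P$ is a polyhedral cone and $|a\cdot n_\Gamma|\leqslant\Lambda\min\{1,d(x,\Gamma)\}^s$ for all its faces, then $[{\bf 1}_P]_{x,a}\leqslant C_P\Lambda$.
\item Let $\psi$ be a diffeomorphism of $\RR^3$ with $\nabla\psi,\nabla\psi^{-1}\in C^s$, and let $\sA=(\det\nabla\psi)(\nabla\psi)^{-1}$. For scalar $f$,
$$
[f\circ\psi]_{x,\sA(x)a}\leqslant C_\psi\big([f]_{\psi(x),a}+|a|\,\|f\|_{L^\infty}\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $F=f\otimes a$. For (2), take $F=\omega\otimes a-a\otimes\omega$, whose norm is $\sqrt2\,|a\times\omega|$.

For (3), the distribution $a\cdot\nabla{\bf 1}_P$ is the sum of the surface measures of the faces, with coefficients $\pm a\cdot n_\Gamma$. Orient $n_\Gamma$ so that $x\cdot n_\Gamma\leqslant0$, and let $Q_\Gamma=\Gamma+\RR_+n_\Gamma$. The surface measure of $\Gamma$ equals $\Div(n_\Gamma{\bf 1}_{Q_\Gamma})$, and $|y-x|\geqslant d(x,\Gamma)$ on $Q_\Gamma$. This gives the required field $F$.

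For (4), let $a\cdot\nabla f=\Div F$, so that $fa-F$ is divergence-free. A change of variables in the weak formulation shows that $\sA\,(fa-F)\circ\psi$ is also divergence-free. Therefore
$$
(\sA(x)a)\cdot\nabla(f\circ\psi)=\Div\big((f\circ\psi)\,(\sA(x)-\sA)a+\sA\,F\circ\psi\big).
$$
It remains to note that $|\sA-\sA(x)|\leqslant C_\psi d_x^{\,s}$ and $d_{\psi(x)}\circ\psi\leqslant C_\psi d_x$.
\end{proof}

\subsection{Patches with edges and vertices}

\begin{definition}\label{def-patch}
A bounded field $\omega_0$, compactly supported if $\DD=\RR^3$, is a {\it singular patch of class $C^{1+s}$ with singular set $\Sigma_0$} if the following holds. For every point $x_0$ there exist an open neighborhood $U$, a diffeomorphism $\psi$ as in Lemma \ref{lem-dir} with $\psi(x_0)=0$, disjoint polyhedral cones $P_1,\dots,P_n$ and vector fields $f_k\in C^s$ such that
$$
\omega_0=\sum_{k=1}^nf_k\,{\bf 1}_{P_k}\circ\psi\quad\text{a.e. in }U,\qquad\Sigma_0\cap U=\psi^{-1}(\Sigma)\cap U .
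$$
Here $\Sigma$ is the set of points which belong to two non-coplanar faces, of the same cone or of different cones. The faces of the patch are the sets $\psi^{-1}(\Gamma)\cap U$. The one-sided limits of $\omega_0$ at $x\in U$ are the vectors $f_k(x)$ such that $\psi(x)\in\overline{P_k}$.
\end{definition}

\begin{proposition}\label{prop-patch}
Let $\omega_0$ be as in Theorem \ref{th1}, and let $\varepsilon=0$. For every $x$ there exist vectors $a,b,c$ such that $|e|+[\omega_0]_{x,e}\leqslant C_0$ for $e\in\{a,b,c\}$,
$$
\min\{1,d(x,\Sigma_0)\}^{2s}\leqslant C_0|b\times c|,\qquad\text{and, for a.e. }x,\qquad|\omega_0(x)-a|\leqslant C_0|b\times c|^{\frac12}.
$$
\end{proposition}

\begin{proof}
For each chart, choose $r_0\leqslant1$ such that $B(0,2r_0)\subset\psi(U)$. Finitely many of the sets $\psi^{-1}(B(0,r_0))$ cover the support of $\omega_0$, up to periodicity. The remaining points stay at a positive distance from this support. For them we take $a=0$ and $b,c$ orthonormal, and we use Lemma \ref{lem-dir}(1).

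Now fix a chart and let $\xi=\psi(x)\in B(0,r_0)$. Set $\delta=d(\xi,\Sigma)$ if $\Sigma\neq\emptyset$, in which case $0\in\Sigma$, and $\delta=1$ otherwise. Then $\min\{1,d(x,\Sigma_0)\}\leqslant C_0\delta\leqslant C_0$. We shall use Hoffman's inequality \cite{Ho}: for finitely many closed convex polyhedral cones $K_i$ with vertex $0$,
\begin{equation}\label{hoff}
d\Big(\xi,\bigcap K_i\Big)\leqslant C_0\sum d(\xi,K_i).
\end{equation}
It extends to finite unions of such cones, by selecting the nearest piece of each union. We first construct three bounded vectors $\tilde e=\tilde a,\tilde b,\tilde c$ such that
\begin{equation}\label{faces}
|\tilde e\cdot n_\Gamma|\leqslant C_0\,d(\xi,\Gamma)^s\qquad\text{for all the faces }\Gamma\text{ of }P_1,\dots,P_n .
\end{equation}

Let $\Gamma_0$ be a face nearest to $\xi$, and let $e_1,e_2$ be an orthonormal basis of its plane. If there is no face, take any orthonormal pair. When $\Gamma$ is not coplanar with $\Gamma_0$, \eqref{hoff} gives $\delta\leqslant d(\xi,\Gamma\cap\Gamma_0)\leqslant C_0d(\xi,\Gamma)$. Thus $\tilde b=\delta^se_1$ and $\tilde c=\delta^se_2$ satisfy \eqref{faces}.

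If $\Sigma=\emptyset$ or $\xi\notin\bigcup P_k$, take $\tilde a=0$. Otherwise let $\xi\in P_k$ and $\tilde f=(\sA^{-1}f_k)\circ\psi^{-1}\in C^s$. The tangency assumption says that $\tilde f\cdot n_\Gamma$ vanishes on $\overline{P_k}\cap\Sigma\cap\Gamma\cap B(0,2r_0)$. The points of $\overline{P_k}\cap\Sigma\cap\Gamma$ nearest to $\xi$ lie in $B(0,2r_0)$, so \eqref{hoff} yields
$$
|\tilde f(\xi)\cdot n_\Gamma|\leqslant C_0\big(\delta+d(\xi,\Gamma)\big)^s\qquad\text{for every face }\Gamma .
$$
Let $\tilde a$ be the orthogonal projection of $\tilde f(\xi)$ on $\bigcap\{n_\Gamma^\perp:\ d(\xi,\Gamma)\leqslant\delta\}$. There are only finitely many families of faces, hence $|\tilde a-\tilde f(\xi)|\leqslant C_0\delta^s$. Then $\tilde a$ satisfies \eqref{faces}: the left side vanishes if $d(\xi,\Gamma)\leqslant\delta$, and the last two inequalities apply otherwise.

Let $a,b,c$ be the images of $\tilde a,\tilde b,\tilde c$ by $\sA(x)$. By Lemma \ref{lem-dir}(3) and (4), $[{\bf 1}_{P_k}\circ\psi]_{x,e}\leqslant C_0$ for all $k$ and $e\in\{a,b,c\}$. Since $x$ stays away from the complement of $U$,
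$$
\Big|\omega_0-\sum_kf_k(x)\,{\bf 1}_{P_k}\circ\psi\Big|\leqslant C_0\,d_x^{\,s}\qquad\text{a.e. in }\RR^3 .
$$
Lemma \ref{lem-dir}(1) then gives $[\omega_0]_{x,e}\leqslant C_0$. Finally, $\delta^{2s}\leqslant C_0|b\times c|$ and $|\omega_0(x)-a|\leqslant C_0\delta^s$.
\end{proof}

\subsection{Smoothing effects with bounded vorticity}
We recall the classical $H^1$ theory, see for instance \cite{RRS}. For divergence-free $v_0\in H^1$, the system \eqref{NS} has a unique maximal solution $v\in C([0,T^\star);H^1)\cap L^2_{\rm loc}([0,T^\star);H^2)$. It belongs to $C^\infty((0,T^\star);H^k)$ for all $k$, and its $L^2$ norm does not increase. If $T^\star<\infty$, then $\|\omega(t)\|_{L^2}\to\infty$ as $t\to T^\star$. When $v_0\in\YY$, we also have
\begin{equation}\label{start}
\limsup_{t\to0}\|\omega(t)\|_{L^\infty}\leqslant\|\omega_0\|_{L^\infty}.
\end{equation}
Indeed, $\omega=e^{\nu t\Delta}\omega_0+\mathcal{B}\omega$ with $\mathcal{B}f=\int_0^te^{\nu(t-\tau)\Delta}\curl(v\times f)\,d\tau$. For small $t_0$, the norm of $\mathcal{B}$ on $L^\infty(0,t_0;L^2)$ and on $L^\infty(0,t_0;L^\infty)$ is at most $C_\nu t_0^{1/4}\|v\|_{L^\infty L^6}$. Summing the Neumann series gives \eqref{start}.

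The a priori estimates will be proved in the normalized setting
\begin{equation}\label{boot}
0<\nu\leqslant1,\qquad0<T<\min\{1,T^\star\},\qquad\|v_0\|_{\YY}\leqslant1,\qquad\sup_{t\in[0,T]}\|\omega(t)\|_{L^\infty}\leqslant6 .
\end{equation}
Let $H\geqslant0$ be the integer such that $h\triangleq2^{-H}$ satisfies $h/2<\nu^{1/4}\leqslant h$. For $q\geqslant0$ we set
\begin{equation}\label{rates}
\bar q=\min\{q,H\},\qquad r_q=2^{-\bar q},\qquad\sigma(t)=\frac h{\sqrt t},\qquad\gamma_q(t)=\bar q+\frac1s+\sigma(t).
\end{equation}

\begin{lemma}\label{lem-smooth}
Assume \eqref{boot}. For $t\in(0,T]$ and $q\geqslant0$,
\begin{gather}
\|\nabla\Delta_{q-1}v\|_{L^\infty}\leqslant C,\qquad\|v-S_{q-3}v\|_{L^\infty}\leqslant C2^{-q},\label{s1}\\
\sum_{j>6H}\|\nabla\Delta_jv\|_{L^\infty}\leqslant Ch\sigma,\qquad\|\nabla v\|_{C^{1/2}}\leqslant Ch^{-4}t^{-\frac12},\label{s2}\\
\sum_{j\leqslant q+2}\|\nabla\Delta_jv\|_{L^\infty}\leqslant C\gamma_q,\qquad\|\nabla v\|_{L^\infty}\leqslant C\gamma_H .\label{s3}
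\end{gather}
\end{lemma}

\begin{proof}
By \eqref{LP} and the energy bound, $\|\Delta_jv\|_{L^\infty}\leqslant C2^{-j}$ for $j\geqslant-1$. This gives \eqref{s1} and $\|v\times\omega\|_{L^\infty}\leqslant C$. Duhamel's formula and \eqref{LP} then yield, for $j\geqslant0$,
$$
\|\nabla\Delta_jv(t)\|_{L^\infty}\leqslant Ce^{-\nu t4^j/C}+C2^j\int_0^te^{-\nu\tau4^j/C}d\tau\leqslant C2^{-j}\nu^{-1}t^{-\frac12}.
$$
Since $\nu^{-1}\leqslant16h^{-4}$, we get \eqref{s2}. For \eqref{s3}, use \eqref{s1} when $j\leqslant6H$ and \eqref{s2} when $j>6H$.
\end{proof}

\section{Uniform lifespan}\label{sec-life}

\subsection{General statement and applications}
Given $v_0\in\YY$, $M>0$ and the parameters $s,\varepsilon$ of Definition \ref{def-dir}, we set
$$
\|a\|_x\triangleq|a|+M^{-1}[\omega_0]_{x,a}.
$$

\begin{theorem}\label{th-gen}
There exists an absolute constant $c_1>0$ with the following property. Let $s,m\in(0,1]$, $v_0\in\YY$, $M\geqslant\|v_0\|_{\YY}$, $0<\nu\leqslant M$ and $0\leqslant\varepsilon\leqslant(\nu/M)^{1/4}$. Assume that for a.e. $x$ there exist $a,b,c\in\RR^3$ such that
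\begin{equation}\label{hyp}
\|a\|_x\leqslant M,\qquad\|b\|_x\leqslant1,\qquad\|c\|_x\leqslant1,\qquad|\omega_0(x)-a|\leqslant M|b\times c|^m .
\end{equation}
Then $v_\nu$ exists on $[0,T]$ with $T=c_1ms/M$, and the following holds for $t\in(0,T]$.
\begin{enumerate}
\item $\|\omega_\nu(t)\|_{L^\infty}\leqslant5M$ and $\|\omega_\nu(t)\|_{L^2}\leqslant2M$.
\item For every $x$ and all $b,c$ with $\|b\|_x,\|c\|_x\leqslant1$ and $b\times c\neq0$,
$$
\big|\nabla v_\nu\big(t,\Psi_\nu(t,x)\big)\big|\leqslant CM\Big(\frac1s\log\frac8{|b\times c|}+\frac{(\nu/M)^{1/4}}{\sqrt{Mt}}\Big).
$$
\item Let $\cO$ be a ball and let $X,Y\in C^s(\cO)$ satisfy $\|X(x)\|_x,\|Y(x)\|_x\leqslant1$ on $\cO$ and $\inf_{\cO}|X\times Y|>0$. Then $\nabla\Psi_\nu(t)$ is bounded on $\cO$ and $X\cdot\nabla\Psi_\nu(t)$ is bounded in $C^{s/80}(\cO)$, uniformly in $t$ and $\nu$.
\end{enumerate}
\end{theorem}

\begin{remark}
The assumption contains the usual striated regularity. Let $s<1$, $X\in C^s$ and $\Div(\omega_0\otimes X)\in B^{s-1}_{\infty,\infty}$. Treating the low frequencies separately, we can write $\Div(\omega_0\otimes X)=\Div G$ with $G\in C^s$. The choice $F=\omega_0\otimes(X(x)-X)+G-G(x)$ shows that $[\omega_0]_{x,X(x)}\leqslant C_0$. Hence the nondegenerate families of vector fields used in \cite{GS,Da} give \eqref{hyp} with $a=0$.
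\end{remark}

We first deduce the results of the Introduction, using also Theorem \ref{th-limit} below.

\begin{proof}[Proof of Theorem \ref{th1}]
Take the vectors of Proposition \ref{prop-patch} and divide $b,c$ by a large constant. Then \eqref{hyp} holds with $m=\frac12$, $\varepsilon=0$ and some $M\geqslant1$. Theorem \ref{th-gen} gives assertion (1) and the gradient estimate in (3). Theorem \ref{th-limit} gives assertion (2).

Consider now a point of a face $\psi^{-1}(\Gamma)$ outside $\Sigma_0$, and a basis $e_1,e_2$ of the plane of $\Gamma$. The faces not coplanar with $\Gamma$ stay away from this point. As in the proof of Proposition \ref{prop-patch}, small multiples of $\sA e_1$ and $\sA e_2$ satisfy the assumptions of Theorem \ref{th-gen}(3) in a ball around it. Thus the restriction of $\Psi_\nu(t)\circ\psi^{-1}$ to the plane of $\Gamma$ is locally bounded in $C^{1+s/80}$. It is a uniform immersion, because $\nabla\Psi_\nu$ is bounded there and has determinant one.
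\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $M=2\max\{1,\|v_0\|_{\YY},\sqrt A\}$, $m=1$, $\varepsilon=0$, $a=\omega_0(x)$ and $b=c=0$. For a.e. $x$ we have $|a\times\omega_0|\leqslant\frac14M^2d_x^{\,s}$, so $\|a\|_x\leqslant M$ by Lemma \ref{lem-dir}(2). Theorems \ref{th-gen} and \ref{th-limit} apply.
\end{proof}

\begin{coro}\label{cor-pert}
Let $v_0$ be as in Theorem \ref{th1} or Theorem \ref{th2}, and let $\kappa>0$. There exist $T,C_0>0$ such that assertion {\rm(1)} of Theorem \ref{th1} holds for all $\nu\in(0,1]$ and all data $v_0+v_0'$ with $\|v_0'\|_{\YY}\leqslant\nu^\kappa$.
\end{coro}

\begin{proof}
The datum $v_0$ satisfies \eqref{hyp} for some $M\geqslant1$, and we may lower $s$ so that $s\leqslant4\kappa$. Let $M'\geqslant4M$ and $\varepsilon=(\nu/M')^{1/4}$, so that $\nu^\kappa\leqslant(M')^{1/4}d_x^{\,s}$. Put $a'=a+\omega_0'(x)$. By Lemma \ref{lem-dir}(1) and subadditivity,
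$$
[\omega_0+\omega_0']_{x,e}\leqslant CM^2(M')^{\frac14}\qquad\text{for }e\in\{a',b,c\}.
$$
If $M'$ is large in terms of $M$, the perturbed datum therefore satisfies \eqref{hyp} with the constant $M'$ and the vectors $a',b/2,c/2$.
\end{proof}

\subsection{A priori estimates}
In this subsection we assume \eqref{boot}, take $M=1$ and $\varepsilon\leqslant\nu^{1/4}$, and drop the index $\nu$. A continuous path $x:[0,T]\to\RR^3$ is called a {\it pseudo-trajectory} if
\begin{equation}\label{pseudo}
|x(t)-z(t)|\leqslant h\quad\text{on }[0,T],\qquad\text{where}\quad z(t)\triangleq x(0)+\int_0^tv(\tau,x(\tau))\,d\tau .
\end{equation}
A vector $a(t)$ is {\it stretched} along this path if $\dot a=\nabla v(t,x(t))\,a$. By \eqref{s3}, the coefficients of this linear equation are integrable on $[0,T]$.

\subsubsection{Persistence of a regular direction}

\begin{proposition}\label{prop-one}
There exists an absolute constant $c_0>0$ such that the following holds if $T\leqslant c_0s$. Let $a(t)$ be stretched along a pseudo-trajectory, with $\|a(0)\|_{x(0)}\leqslant1$, and let $w(t,y)=a(t)\cdot\nabla v(t,y)$. Then $|a(t)|\leqslant2$ and, for $t\in(0,T]$, $q\geqslant0$ and $y\in\RR^3$,
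\begin{gather}
\sum_{j\geqslant q}|\Delta_jw(t,x(t))|\leqslant C\gamma_q\,r_q^{s/2},\label{p-tail}\\
|S_{q+3}w(t,y)-w(t,x(t))|\leqslant C\gamma_q\,r_q^{-s/2}\big(r_q+|y-x(t)|\big)^s.\label{p-low}
\end{gather}
\end{proposition}

\begin{proof}
Write $w_q=\Delta_qw$, $x=x(t)$ and $\beta(t)=w(t,x(t))=\dot a(t)$. Let $\lambda\geqslant1$ be a parameter, and assume that $\lambda T\leqslant\frac s2\log2$. Until $\lambda$ is fixed, the constants $C$ do not depend on it. For $q\geqslant0$ we introduce the weights
$$
\rho_q(t,y)=\big(r_q^2+|y-z(t)|^2\big)^{\frac12},\qquad\theta_q(t)=\exp\Big(\lambda\int_0^t\gamma_q\,d\tau\Big),\qquad\phi_q=\theta_q\,\rho_q^{\,s}.
$$
The function $\rho_q$ is $1$-Lipschitz in $y$ and $\rho_q\geqslant\max\{2^{-q},h\}$, so \eqref{conv} applies to it. Moreover,
\begin{equation}\label{weights}
|y-x|\leqslant2\rho_q(y),\qquad\rho_j\leqslant\rho_q\quad\text{and}\quad\theta_q\leqslant\theta_j\leqslant2^{s(\bar\jmath-\bar q)/2}\theta_q\quad\text{for }j\geqslant q .
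\end{equation}
Define
$$
\cM\triangleq\max\Big\{\sup_{t\leqslant T}\frac{|a(t)|}{\theta_0(t)},\ \sup_{q\geqslant0,\ t\leqslant T,\ y}\frac{|w_q(t,y)|}{\phi_q(t,y)}\Big\}.
$$
It is finite, since $|w_q|\leqslant C|a|$ and $\phi_q\geqslant h^s$. We shall prove that $\cM\leqslant C$. The spectral localization, \eqref{conv} and \eqref{s1} give
\begin{equation}\label{grad}
|\nabla w_j|\leqslant C\cM2^j\phi_j\quad(j\geqslant0),\qquad|w_{-1}|+|\nabla w_{-1}|\leqslant C\cM\theta_0 ,
\end{equation}
and \eqref{s2} gives
\begin{equation}\label{far}
\sum_{j>6H}\|w_j\|_{L^\infty}\leqslant C\cM\,\theta_0\,h^s\sigma .
\end{equation}

\smallskip
$\bullet$ {\it Step 1: high frequencies at the particle.} We claim that
\begin{equation}\label{tail}
\sum_{j\geqslant J}|w_j(x)|\leqslant C\cM\,\gamma_J\,\theta_J\,2^{-Js}\qquad\text{for }0\leqslant J\leqslant H .
\end{equation}
The terms $j>6H$ are covered by \eqref{far}. For the others, $\rho_j(x)\leqslant\sqrt2\,r_j$ by \eqref{pseudo}, so \eqref{weights} gives $|w_j(x)|\leqslant C\cM\theta_J2^{-Js}2^{-s(\bar\jmath-J)/2}$. The claim follows from
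$$
\sum_{j=J}^{6H}2^{-s(\bar\jmath-J)/2}\leqslant\frac Cs+5H\,2^{-s(H-J)/2}\leqslant\frac Cs+5J .
$$
Taking $J=0$ and using \eqref{grad}, we obtain
\begin{equation}\label{adot}
|\dot a|\leqslant C\cM\gamma_0\theta_0,\qquad\text{hence}\qquad|a(t)|\leqslant\Big(1+\frac{C\cM}\lambda\Big)\theta_0(t).
\end{equation}

\smallskip
$\bullet$ {\it Step 2: low frequencies.} We claim that $W_q\triangleq S_{q+3}w-\beta$ satisfies
\begin{equation}\label{low}
|W_q|\leqslant C\cM\,\gamma_q\,\phi_q .
\end{equation}
Fix $y$, put $\rho=\rho_q(y)$, and let $J$ be the smallest nonnegative integer with $2^{-J}\leqslant\rho$. Then $J\leqslant\bar q$. We split
$$
W_q(y)=\sum_{-1\leqslant j<J}\big(w_j(y)-w_j(x)\big)+\sum_{J\leqslant j\leqslant q+2}w_j(y)-\sum_{j\geqslant J}w_j(x).
$$
In the first sum, the term $j=-1$ is at most $C\cM\theta_0\min\{1,\rho\}\leqslant C\cM\phi_q(y)$. For $0\leqslant j<J$ we have $\rho<2^{-j}=r_j$, and hence $\rho_j\leqslant C2^{-j}$ on the segment $[x,y]$. By \eqref{grad},
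$$
|w_j(y)-w_j(x)|\leqslant C\cM\,\theta_j\,2^{j(1-s)}\rho\leqslant C\cM\,\theta_q\,\rho^s .
$$
There are at most $\bar q$ such terms. In the second sum $r_j\leqslant2^{-J}\leqslant\rho$, so that $\phi_j(y)\leqslant C\phi_q(y)$. At most $6\bar q+3$ of its terms have $j\leqslant6H$, and the others are covered by \eqref{far}. The third sum is bounded by \eqref{tail}. This proves \eqref{low}.

\smallskip
$\bullet$ {\it Step 3: the equation of $w_q$.} Since $a$ and $\beta$ do not depend on $y$, and $\dot a\cdot\nabla v=\mathbb{P}\Div(v\odot\beta)$, differentiating \eqref{NS} gives for $t>0$
$$
(\partial_t-\nu\Delta)w_q=-\cT_q\big(v\odot(w-\beta)\big),\qquad\cT_q\triangleq\Delta_q\mathbb{P}\Div .
$$
The kernel of $\cT_q$ has the form $2^{4q}k(2^q\cdot)$. Set $u_q=S_{q-3}v$, which vanishes for $q\leqslant2$, and $\tilde w_q=\sum_{|j-q|\leqslant2}w_j$. By inspection of the spectra,
$$
\cT_q\big(u_q\odot(w-\beta)\big)=\cT_q(u_q\odot\tilde w_q),\qquad\cT_q\big((u_j-u_q)\odot w_j\big)=0\quad\text{for }j\geqslant q+3 .
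$$
Furthermore, $\cT_q(U\odot\tilde w_q)=U\cdot\nabla w_q$ for every constant vector $U$, because $w$ is divergence-free. We use this with $U=u_q(y)$, together with $w-\beta=W_q+\sum_{j\geqslant q+3}w_j$. With the notation $\cL_q=\partial_t+u_q\cdot\nabla-\nu\Delta$, we find
\begin{align*}
\cL_qw_q(y)=&-\cT_q\big((u_q-u_q(y))\odot\tilde w_q\big)(y)-\cT_q\big((v-u_q)\odot W_q\big)(y)\\
&-\sum_{j\geqslant q+3}\cT_q\big((v-u_j)\odot w_j\big)(y).
\end{align*}
Each term is estimated with \eqref{conv}. The first one occurs only for $q\geqslant3$. It is at most $C\cM\gamma_q\phi_q$, since $\|\nabla u_q\|_{L^\infty}\leqslant C\gamma_q$ and $|\tilde w_q|\leqslant C\cM\phi_q$. The second one has the same bound, by \eqref{s1} and \eqref{low}. By \eqref{s1} and \eqref{weights}, the third one is at most $C\cM\phi_q\sum_{j\geqslant q}2^{q-j}2^{(j-q)/2}$. Consequently,
\begin{equation}\label{source}
|\cL_qw_q|\leqslant C\cM\,\gamma_q\,\phi_q .
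\end{equation}

\smallskip
$\bullet$ {\it Step 4: maximum principle.} By \eqref{pseudo}, \eqref{s1} and \eqref{s3},
$$
|u_q(y)-\dot z|\leqslant C\gamma_q|y-x|+C2^{-q}\leqslant C\gamma_q\,\rho_q(y).
$$
In addition, $\nu|\Delta\rho_q^{\,s}|\leqslant C\nu\rho_q^{\,s-2}\leqslant C\rho_q^{\,s}$, because $\nu\leqslant h^2$. Hence, for $\lambda$ large,
$$
\cL_q\phi_q\geqslant(\lambda-C)\gamma_q\phi_q\geqslant\tfrac\lambda2\,\gamma_q\phi_q .
$$
At the initial time, $a(0)\cdot\nabla\omega_0=\Div F$ with $|F|\leqslant2d_{x(0)}^{\,s}\leqslant C\rho_q^{\,s}$, since $\varepsilon\leqslant h$. As $w_q(0)=\Delta_q(-\Delta)^{-1}\curl\Div F$, estimate \eqref{conv} gives $|w_q(0)|\leqslant C\phi_q(0)$.

For a suitable $C$ and any unit vector $e$, consider the function $C(1+\cM/\lambda)\phi_q-e\cdot w_q$. It is continuous on $[0,T]\times\RR^3$ and nonnegative at $t=0$. By \eqref{source} it is a supersolution of $\cL_q$ for $t>0$, and it tends to $+\infty$ as $|y|\to\infty$, uniformly in $t$. It is therefore nonnegative. Together with \eqref{adot}, this yields
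$$
\cM\leqslant C+\frac C\lambda\,\cM .
$$
We now fix $\lambda$ as a large absolute constant, and we get $\cM\leqslant C$.

If $T\leqslant c_0s$ with $c_0$ small, the restriction on $\lambda T$ is met and $\int_0^T\gamma_0\leqslant c_0+2\sqrt{c_0}$. Thus $\theta_0\leqslant2$, and the first inequality in \eqref{adot} gives $|a(t)-a(0)|\leqslant1$. Finally, $\theta_q\leqslant2r_q^{-s/2}$ by \eqref{weights}. Hence \eqref{p-tail} follows from \eqref{tail} with $J=\bar q$, and \eqref{p-low} follows from \eqref{low}.
\end{proof}

\subsubsection{Logarithmic estimate and transverse vorticity}

\begin{proposition}\label{prop-two}
There exists an absolute constant $c_1\in(0,c_0]$ such that the following holds if $m\in(0,1]$ and $T\leqslant c_1ms$. Let $x(t)$ be a pseudo-trajectory, and let $\|b_0\|_{x(0)},\|c_0'\|_{x(0)}\leqslant1$ with $N_0\triangleq b_0\times c_0'\neq0$. Then
\begin{equation}\label{logest}
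|\nabla v(t,x(t))|\leqslant C\Big(\frac1s\log\frac8{|N_0|}+\sigma(t)\Big).
\end{equation}
Moreover, every stretched vector with $|e(0)|\leqslant|N_0|^m$ satisfies $|e(t)|\leqslant2$ on $[0,T]$.
\end{proposition}

\begin{proof}
Let $b(t),c(t)$ be the stretched vectors starting from $b_0,c_0'$. Their length is at most $2$ by Proposition \ref{prop-one}. Since $\Div v=0$, the product $N=b\times c$ solves $\dot N=-(\nabla v)^TN$, and it does not vanish. Set $\ell(t)=\log_2(8/|N(t)|)\geqslant1$.

Every trace-free matrix $G$ satisfies
\begin{equation}\label{alg}
|G|\leqslant C|G-G^T|+C\,\frac{|Gb|+|Gc|}{|N|}.
\end{equation}
Indeed, take an orthonormal basis whose first two vectors span the plane of $b$ and $c$. These two vectors are combinations of $b,c$ with coefficients at most $2/|N|$, which controls the first two columns of $G$. The entries $G_{13},G_{23}$ are then controlled by the antisymmetric part, and $G_{33}$ by the trace.

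Fix $t$ and let $J=\lceil2\ell/s\rceil$. If $J>H$, then \eqref{s3} gives $|\nabla v|\leqslant C\gamma_J$. If $J\leqslant H$, we apply \eqref{alg} to $G=\nabla(v-S_Jv)(t,x(t))$. Its antisymmetric part is bounded by $C\|\omega\|_{L^\infty}$, and \eqref{p-tail} gives
$$
|Gb|+|Gc|\leqslant C\gamma_J2^{-Js/2}\leqslant C\gamma_J|N| .
$$
Since $\|\nabla S_Jv\|_{L^\infty}\leqslant C\gamma_J$, we obtain in both cases
$$
|\nabla v(t,x(t))|\leqslant C\gamma_J\leqslant C\big(\ell(t)/s+\sigma(t)\big).
$$
It follows that $|\dot\ell|\leqslant C\gamma_0\ell$, so $\ell(t)\leqslant2\ell(0)$ when $c_1$ is small. This proves \eqref{logest}. By Gronwall's lemma,
$$
|e(t)|\leqslant|N_0|^m\,\big(8/|N_0|\big)^{CT/s}\exp(C\sqrt T).
$$
Since $|N_0|\leqslant1$ and $T/s\leqslant c_1m$, the right side is at most $2$ for small $c_1$.
\end{proof}

\subsection{Proof of Theorem \ref{th-gen}}
The field $M^{-1}v_\nu(t/M,x)$ solves the Navier--Stokes equations with viscosity $\nu/M$. We may therefore assume that $M=1$, and we drop the index $\nu$. The constant $c_1$ will be decreased finitely many times.

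\smallskip
\ding{202} {\it Improvement of the vorticity bound.} Assume \eqref{boot} with $T\leqslant c_1ms$. Let $B$ be a standard Brownian motion in $\RR^3$, and let $\Phi_t$ be the random flow
\begin{equation}\label{sflow}
\Phi_t(x)=x+\int_0^tv(\tau,\Phi_\tau(x))\,d\tau+\sqrt{2\nu}\,B_t .
\end{equation}
Consider the event $\mathcal{G}=\{\sqrt{2\nu}\sup_{t\leqslant T}|B_t|\leqslant h\}$. On $\mathcal{G}$, each path $t\mapsto\Phi_t(x)$ is a pseudo-trajectory, and $\nabla\Phi_t(x)e$ is stretched along it for every vector $e$. Let $x$ satisfy \eqref{hyp}. We apply Proposition \ref{prop-one} to $a$, and Proposition \ref{prop-two} to $\omega_0(x)-a$; the latter vector is zero if $b\times c=0$. This gives
$$
\|\nabla\Phi_t\,\omega_0\|_{L^\infty}\leqslant4\qquad\text{on }\mathcal{G}.
$$
By Doob's inequality, the complement of $\mathcal{G}$ has probability at most $6\nu T/h^2\leqslant6Th^2$. For every path, \eqref{s3} and the smallness of $c_1$ give
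$$
\|\nabla\Phi_t\,\omega_0\|_{L^\infty}\leqslant\exp\big(C(HT+T/s+\sqrt T)\big)\leqslant2h^{-1}.
$$
Lemma \ref{lem-CI} now yields
\begin{equation}\label{five}
\|\omega(t)\|_{L^\infty}\leqslant4+12Th\leqslant5 .
\end{equation}
Moreover, \eqref{vort} and $\|\nabla v\|_{L^2}=\|\omega\|_{L^2}$ give $\frac12\frac d{dt}\|\omega\|_{L^2}^2\leqslant\|\omega\|_{L^\infty}\|\omega\|_{L^2}^2$. Hence $\|\omega(t)\|_{L^2}\leqslant e^{5T}\leqslant2$.

\smallskip
\ding{203} {\it Lower bound on the lifespan.} Let $T_1$ be the supremum of the times $T\leqslant c_1ms$ for which \eqref{boot} holds. By \eqref{start}, $T_1>0$. The $L^2$ bound on $\omega$ implies $T^\star>T_1$. Then \eqref{five} and the continuity of $\|\omega(t)\|_{L^\infty}$ for $t>0$ force $T_1=c_1ms$. This proves assertion (1). Assertion (2) is \eqref{logest} along the trajectories of $\Psi$.

\smallskip
\ding{204} {\it Tangential regularity of the flow.} By \eqref{logest}, $|\nabla v|\leqslant C_0(1+\sigma)$ along the trajectories starting in $\cO$. Thus $|\nabla\Psi(t)|\leqslant C_0$ on $\cO$. Let $x(t),x'(t)$ be two such trajectories, with $\delta=|x(0)-x'(0)|\in(0,1]$. Then $|x(t)-x'(t)|\leqslant C_0\delta$. Let $a(t),a'(t)$ be the vectors stretched along them from $X(x(0)),X(x'(0))$, and let $w,w'$ be the corresponding derivatives of $v$. We have to estimate $E=a-a'$.

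Choose $q$ with $2^{-q-1}<\delta\leqslant2^{-q}$, and write
$$
\dot E=\nabla S_{q+3}v(x')\,E+\big(w(x)-S_{q+3}w(x')\big)-\big(w'-S_{q+3}w'\big)(x').
$$
By \eqref{s3}, \eqref{p-low} and \eqref{p-tail}, $|\dot E|\leqslant C\gamma_q|E|+C_0\gamma_qr_q^{s/2}$. For small $c_1$ we have $\exp(C\int_0^T\gamma_q)\leqslant Cr_q^{-s/4}$, and therefore
$$
|E(t)|\leqslant C_0(1+\bar q)\,r_q^{s/4}\leqslant C_0\max\{\delta,h\}^{s/5}.
$$
If $\delta\geqslant h^{16}$, this is at most $C_0\delta^{s/80}$. If $\delta<h^{16}$, we subtract the equations satisfied by $\nabla\Psi$ along the two trajectories and use \eqref{s2}. We get
$$
|\nabla\Psi(t,x(0))-\nabla\Psi(t,x'(0))|\leqslant C_0h^{-4}\delta^{\frac12}\leqslant C_0\delta^{\frac14},
$$
so that $|E(t)|\leqslant C_0(\delta^{1/4}+\delta^s)$. This proves assertion (3). \qed

\section{Inviscid limit}\label{sec-limit}

We now show that a uniform vorticity bound is enough for the inviscid limit. The velocity estimate follows the arguments of \cite{Yu,Ch2}. The strong convergence of the vorticity is the three-dimensional analogue of \cite{CDE,CCS}.

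\begin{theorem}\label{th-limit}
Let $v_0\in\YY$ and $T,K>0$. Assume that, for all $\nu\in(0,1]$, the solution $v_\nu$ exists on $[0,T]$ and satisfies $\|v_\nu(t)\|_{\YY}\leqslant K$. Then assertion {\rm(2)} of Theorem \ref{th1} holds, with $C_0$ depending only on $K$ and $T$.
\end{theorem}

\begin{proof}
We write $\mathcal{F}(r)=r\log(e+1/r)$.

{\bf(1)} {\it Velocity.} Let $0<\nu'\leqslant\nu$ and $U=v_\nu-v_{\nu'}$, which is bounded in $L^2\cap L^\infty$. The energy identity reads
$$
\frac12\frac d{dt}\|U\|_{L^2}^2+\nu\|\nabla U\|_{L^2}^2=-\int(U\cdot\nabla v_{\nu'})\cdot U-(\nu-\nu')\int\nabla v_{\nu'}:\nabla U .
$$
By Lemma \ref{lem-Yu}, the right side is at most $C_0\mathcal{F}(\|U\|_{L^2}^2)+C_0\nu$. Lemma \ref{lem-Os} gives
$$
\|v_\nu(t)-v_{\nu'}(t)\|_{L^2}^2\leqslant C_0(\nu t)^{\exp(-C_0t)} .
$$
Thus $v_\nu$ converges in $C([0,T];L^2)$, at the announced rate, to a solution $v$ of (E) with $\|v(t)\|_{\YY}\leqslant K$. Every solution of (E) in the class of the statement has $\partial_tv\in L^\infty(0,T;L^2)$. The same computation with $\nu=\nu'=0$ is therefore justified, and it proves uniqueness.

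{\bf(2)} {\it Vorticity.} The field $\omega=\curl v$ solves \eqref{vort} with $\nu=0$ in the sense of distributions. Let $\omega^\eta$ be its mollification in space at scale $\eta$. Then
$$
\partial_t\omega^\eta+v\cdot\nabla\omega^\eta=\omega\cdot\nabla v+R^\eta,\qquad R^\eta\to0\quad\text{in }L^1(0,T;L^2)\text{ as }\eta\to0 .
$$
This is the commutator lemma \cite[Lemma II.1]{DL}, applied with $v\in L^\infty W^{1,4}$ and $\omega\in L^\infty L^4$. The difference $\zeta=\omega_\nu-\omega^\eta$ is bounded in $L^2\cap L^\infty$ and solves
\begin{gather*}
(\partial_t+v_\nu\cdot\nabla-\nu\Delta)\zeta=\omega_\nu\cdot\nabla(v_\nu-v)+\zeta\cdot\nabla v+g,\\
g=(\omega^\eta-\omega)\cdot\nabla v-R^\eta-(v_\nu-v)\cdot\nabla\omega^\eta+\nu\Delta\omega^\eta .
\end{gather*}
We have $\|\nabla(v_\nu-v)\|_{L^2}=\|\omega_\nu-\omega\|_{L^2}\leqslant\|\zeta\|_{L^2}+\|\omega^\eta-\omega\|_{L^2}$. Using $\|\omega_\nu\|_{L^\infty}\leqslant K$ and Lemma \ref{lem-Yu}, we infer that
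$$
\|\zeta(t)\|_{L^2}^2\leqslant\epsilon(\eta,\nu)+C_0\int_0^t\mathcal{F}\big(\|\zeta\|_{L^2}^2\big)\,d\tau,
$$
where
$$
\epsilon(\eta,\nu)=\|\omega_0-\omega_0^\eta\|_{L^2}^2+C_0\int_0^T\big(\|g\|_{L^2}+\|\omega^\eta-\omega\|_{L^2}\big)\,d\tau .
$$
The last two terms of $g$ tend to zero with $\nu$ for fixed $\eta$, and the first two tend to zero in $L^1L^2$ with $\eta$. Hence $\lim_{\eta\to0}\limsup_{\nu\to0}\epsilon(\eta,\nu)=0$, and Lemma \ref{lem-Os} yields
$$
\lim_{\eta\to0}\ \limsup_{\nu\to0}\ \sup_{t\leqslant T}\|\omega_\nu(t)-\omega^\eta(t)\|_{L^2}=0 .
$$
The family $(\omega_\nu)$ is thus Cauchy in $C([0,T];L^2)$ as $\nu\to0$, and its limit must be $\omega$. Interpolation with the $L^\infty$ bound covers $2<p<\infty$.
\end{proof}

\section{Optimality}\label{sec-opt}

This section contains the proof of Theorem \ref{th3}. Let $g_0$ be a Lipschitz function on $\TT^2$ which vanishes on $\{x_2=0\}$. The solution of \eqref{NS} is global and has the form $v_\nu=(\bar v_\nu,g_\nu)$. Here $\bar v_\nu$ is the planar Navier--Stokes solution with datum $\bar v$, and
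$$
\partial_tg_\nu+\bar v_\nu\cdot\nabla g_\nu-\nu\Delta g_\nu=0,\qquad\|\omega_\nu\|_{L^\infty}\geqslant\|\nabla g_\nu\|_{L^\infty}.
$$
Let $g$ be the transport of $g_0$ by the flow of $\bar v$. We fix $t>0$ and set $\alpha=e^{-2t/\pi}$. In this section the constants $C_0$ depend only on $t$.

\smallskip
\ding{202} {\it The hyperbolic point.} We have $\bar v=(\partial_2\bar\psi,-\partial_1\bar\psi)$, where $-\Delta\bar\psi=\sgn(\sin x_1\sin x_2)$ and $\bar\psi$ is odd across each line $x_i\in\pi\mathbb{Z}$. These lines are invariant, and $\bar v$ is a steady Euler flow. Near the origin $-\Delta\partial_{12}\bar\psi=4\delta_0$, so $\partial_{12}\bar\psi=\frac2\pi\log\frac1{|x|}+O(1)$. Integrating from the axes, we get
$$
\bar v_1=x_1\Big(\frac2\pi\log\frac1{|x|}+O(1)\Big),\qquad\bar v_2=-x_2\Big(\frac2\pi\log\frac1{|x|}+O(1)\Big).
$$
Let $Z=(Z_1,Z_2)$ be the trajectory starting from $(r,r)$. As long as it stays near the origin, $0<Z_2\leqslant Z_1$ and
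$$
\frac d{d\tau}\log\frac1{Z_1}=-\frac2\pi\log\frac1{Z_1}+O(1),\qquad\frac d{d\tau}\log(Z_1Z_2)=O(1).
$$
For small $r$ it therefore stays near the origin up to time $t$, with $Z_1(t)$ comparable to $r^\alpha$ and $Z_2(t)\leqslant C_0r^{2-\alpha}$. Since $g(t,Z(t))=g_0(r,r)$ and $g(t,Z_1(t),0)=0$,
\begin{equation}\label{lower}
C_0\,r^{2-\alpha}\,\|\omega_\nu(t)\|_{L^\infty}\geqslant g_0(r,r)-2\|g_\nu(t)-g(t)\|_{L^\infty}.
\end{equation}

\smallskip
\ding{203} {\it Convergence of the third component.} The planar vorticity is bounded by $1$, so Theorem \ref{th-limit} applies to $(\bar v_\nu,0)$ on $[0,t]$. Interpolating between $L^2$ and $W^{1,4}$, we find $\sup_{[0,t]}\|\bar v_\nu-\bar v\|_{L^\infty}\leqslant C_0\nu^{\kappa_1}$ for some $\kappa_1>0$. With a planar Brownian motion $B$, we have $g_\nu(t,x)=\EE\,g_0(Y_t)$ and $g(t,x)=g_0(y_t)$, where
$$
dY_\tau=-\bar v_\nu(t-\tau,Y_\tau)\,d\tau+\sqrt{2\nu}\,dB_\tau,\qquad\dot y_\tau=-\bar v(y_\tau),\qquad Y_0=y_0=x .
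$$
As $\bar v$ is log-Lipschitz, Lemma \ref{lem-Os} applies to $|Y_\tau-y_\tau|$ with $\eta=C_0\nu^{\kappa_1}+\sqrt{2\nu}\sup_{[0,t]}|B|$. Taking expectations, we obtain for some $\kappa_2>0$
\begin{equation}\label{gconv}
\|g_\nu(t)-g(t)\|_{L^\infty}\leqslant C_0\|\nabla g_0\|_{L^\infty}\,\nu^{\kappa_2}.
\end{equation}

\smallskip
\ding{204} {\it Conclusion.} For $g_0=\delta\sin x_2$, take $r=\nu^{\kappa_2/2}$ in \eqref{lower}. By \eqref{gconv}, $C_0\|\omega_\nu(t)\|_{L^\infty}\geqslant\delta r^{\alpha-1}$ for small $\nu$. This proves assertion (1).

For assertion (2), fix $\varphi\in C_c^\infty(B(0,\frac14))$ with $\varphi(0)=1$. Let $g_0$ be the periodic extension of
$$
\sum_{n\geqslant1}4^{-n}\mu(4^{-n})\,\varphi\big(4^nx-(1,1)\big).
$$
The terms have disjoint supports. Between $x$ and $y$, the gradient of the $n$-th term varies by at most $C\mu(4^{-n})\min\{1,4^n|x-y|\}$, which is bounded by $C\mu(|x-y|)$ because $\mu$ is concave and nondecreasing. Hence $\nabla g_0$ is bounded, has modulus $C\mu$, and vanishes on the lines $x_i\in\pi\mathbb{Z}$. Now
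$$
\omega_0=\big(\partial_2g_0,\,-\partial_1g_0,\,\sgn(\sin x_1\sin x_2)\big).
$$
If the third components at $x$ and $y$ agree, then $|\omega_0(x)-\omega_0(y)|\leqslant C\mu(|x-y|)$. Otherwise one of these lines separates the horizontal projections of $x$ and $y$, and $|\nabla g_0(x)|+|\nabla g_0(y)|\leqslant C\mu(|x-y|)$. In both cases $|\omega_0(x)\times\omega_0(y)|\leqslant C\mu(|x-y|)$. Finally, \eqref{lower} and \eqref{gconv} give, for $r=4^{-n}$ and $n$ large,
$$
C_0\liminf_{\nu\to0}\|\omega_\nu(t)\|_{L^\infty}\geqslant\mu(r)\,r^{\alpha-1}.
$$
Since $\mu(4r)\leqslant4\mu(r)$, the right side is unbounded along this sequence whenever it is unbounded as $r\to0$. \qed

\appendix
\section{Auxiliary lemmas}

We keep the notation $\mathcal{F}(r)=r\log(e+1/r)$. This function is increasing. The first lemma is a form of Osgood's lemma.

\begin{lemma}\label{lem-Os}
If $E\geqslant0$ is bounded and measurable, and $E(\tau)\leqslant\eta+A\int_0^\tau\mathcal{F}(E)$ on $[0,t]$, then
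$$
E(t)\leqslant4e^{2At}\big(\eta+\eta^{\exp(-At)}\big).
$$
\end{lemma}

\begin{proof}
We may assume $\eta>0$. The right side $G$ of the assumption satisfies $G'\leqslant2AG$ when $G\geqslant1$, and $G'\leqslant AG\log(4/G)$ when $G\leqslant1$. The first inequality settles the case $\eta\geqslant1$. The second gives $G(\tau)\leqslant4\eta^{\exp(-A\tau)}$ as long as $G\leqslant1$. If $G$ reaches $1$ before time $t$, then $1\leqslant4\eta^{\exp(-At)}$ and $G(t)\leqslant e^{2At}$.
\end{proof}

The second lemma is the inequality behind Yudovich's uniqueness theorem \cite{Yu}.

\begin{lemma}\label{lem-Yu}
If $\|v\|_{\YY}\leqslant K$ and $\|f\|_{L^\infty}\leqslant K$, then $\int_{\DD}|\nabla v|\,|f|^2\leqslant C_K\,\mathcal{F}(\|f\|_{L^2}^2)$.
\end{lemma}

\begin{proof}
For $p\geqslant2$, the Calder\'on--Zygmund inequality gives $\|\nabla v\|_{L^p}\leqslant CpK$. With $E=\|f\|_{L^2}^2$, H\"older's inequality bounds the integral by $CpK^{1+2/p}E^{1-1/p}$. Take $p=2\log(e+1/E)$.
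\end{proof}

The last lemma is a weak form of the stochastic Cauchy formula of \cite{CI}. We give a proof because our data are not smooth.

\begin{lemma}\label{lem-CI}
Assume \eqref{boot}, and let $\Phi$ be given by \eqref{sflow}. For $t\leqslant T$ and $\varphi\in C_c^\infty(\RR^3;\RR^3)$,
$$
\int_{\RR^3}\omega(t)\cdot\varphi\,dx=\EE\int_{\RR^3}(\nabla\Phi_t\,\omega_0)\cdot\varphi\circ\Phi_t\,dx .
$$
In particular, $\|\omega(t)\|_{L^\infty}\leqslant\EE\,\|\nabla\Phi_t\,\omega_0\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Let $\Phi_{\tau,t}$ be the random flow started at time $\tau$. The noise is additive, $\Div v=0$, and $\nabla v\in L^1(0,T;C^{1/2})$ by \eqref{s2}. For every Brownian path, $\Phi_{\tau,t}$ is therefore a volume-preserving $C^1$ diffeomorphism. Its gradient has a deterministic bound and is continuous in $\tau\in[0,t]$.

For $\tau>0$, let $\zeta$ be the smooth, rapidly decaying solution on $[\tau,t]\times\RR^3$ of the adjoint problem
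$$
\partial_{t'}\zeta+v\cdot\nabla\zeta+(\nabla v)^T\zeta+\nu\Delta\zeta=0,\qquad\zeta(t)=\varphi .
$$
By \eqref{vort}, $\int\omega\cdot\zeta$ is constant in time. By It\^o's formula, $t'\mapsto\nabla\Phi_{\tau,t'}(x)^T\zeta(t',\Phi_{\tau,t'}(x))$ is a bounded martingale. Hence
$$
\int\omega(t)\cdot\varphi=\int\omega(\tau)\cdot\zeta(\tau)=\EE\int\omega(\tau)\cdot\big(\nabla\Phi_{\tau,t}^T\,\varphi\circ\Phi_{\tau,t}\big).
$$
For each path, the fields in parentheses are supported in a fixed compact set and converge boundedly as $\tau\to0$, while $\omega(\tau)\to\omega_0$ in $L^2_{\rm loc}$. The inner integral has a deterministic bound, so dominated convergence gives the formula. The last assertion follows by duality, since $\Phi_t$ preserves volume.
\end{proof}

\end{document}
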